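\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Up}{\Upsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{P}
\DeclareMathOperator{\sgn}{sgn}

\title{Slow Motion for the Cahn--Hilliard Equation\\ as the Gradient Flow of the Second-Order $\Gamma$-limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, near a smooth local perimeter minimizer in an analytic domain and on the time scale $\e^{-1}$, the Cahn--Hilliard and the mass-preserving Allen--Cahn equations converge to the gradient flow of the second-order $\Gamma$-limit of their energy. The initial data need only converge together with their energies, the minimizer may be degenerate, and the time scale is optimal. The main tool is a \L ojasiewicz--Simon inequality that is uniform in $\e$ and holds in every dimension.
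\end{abstract}

\section{Introduction}

We study the long-time behavior of the gradient flows of the Cahn--Hilliard functional
\begin{equation}\label{G}
G_\e(u):=\int_\Omega \e^{-1}W(u)+\e|\nabla u|^2\,dx,\qquad W(s):=(1-s^2)^2,
\end{equation}
under the constraint
\begin{equation}\label{mass}
\int_\Omega u\,dx=m\in(-1,1).
\end{equation}
Throughout, $\Omega\subset\R^n$, $n\ge2$, is a bounded connected open set of class $C^\infty$ with $|\Omega|=1$. Let $\mu:=-2\e\Delta u+\e^{-1}W'(u)$ and let $\bar\mu$ be its mean. The flows are the \emph{Cahn--Hilliard equation} and the \emph{mass-preserving Allen--Cahn equation}, with Neumann boundary conditions. We list each with the rate $D=D_\e(u)$ at which it dissipates $G_\e$:
\begin{align}
\partial_tu&=\Delta\mu, & D&:=\int_\Omega|\nabla\mu|^2\,dx,\tag{CH}\\
\e\,\partial_tu&=-(\mu-\bar\mu), & D&:=\e^{-1}\int_\Omega(\mu-\bar\mu)^2\,dx.\tag{AC}
\end{align}
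Time is normalized so that interfaces move with speed of order one, by Mullins--Sekerka flow \cite{ABC} and by volume-preserving mean curvature flow \cite{CHL}, respectively.

Write $u_E:=2\chi_E-1$ and $\sigma:=8/3$. By \cite{Modica87,Sternberg}, $G_\e$ $\Gamma$-converges to $\F^{(1)}(u_E)=\sigma\Per(E;\Omega)$. Leoni and Murray \cite{LM,LM2} found the next term of the development $G_\e=\F^{(1)}+\e\F^{(2)}+o(\e)$ at minimizers. For the potential in \eqref{G} it is
\begin{equation}\label{F2}
\F^{(2)}(u_E)=-\tfrac19H_E^2,
\end{equation}
where the constant $H_E$ is the sum of the principal curvatures of $\partial E\cap\Omega$. We use \eqref{F2} as the definition of $\F^{(2)}$ on every set of constant mean curvature.

One of the main reasons for computing $\F^{(2)}$ was \emph{slow motion}. A local perimeter minimizer $E_0$ is at rest for the sharp interface flow. One wants to know how long a solution that starts near $u_{E_0}$ stays there, and how it moves afterwards. For $n=1$ both questions have complete answers \cite{BK,CP,OR}, and the law of motion is formally the gradient flow of the next term in the development of the energy \cite{BNN}.

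For $n\ge2$, laws of slow motion are known in particular geometries and for specially constructed data: bubbles \cite{AF,ABF}, small droplets on the boundary \cite{ACF} and, without the mass constraint, strips \cite{EY}. General minimizers and general data were considered in \cite{MR,LM2}. Assuming
\begin{equation}\label{rate}
G_\e(u_\e(0))\le\sigma\Per(E_0;\Omega)+C\e,
\end{equation}
these papers show that there is no motion for $t=O(\e)$ in the case of (AC) and, near global minimizers, for $t=O(1)$ in the case of (CH). As noted in \cite{BMR}, the first interval disappears as $\e\to0$. Under \eqref{rate} the argument of \cite{BK} can in fact be pushed to $t=o(\e^{-1})$, but this depends on the rate in \eqref{rate}, and it does not say whether or how the interface then moves. Convergence theorems based on relative energies, such as \cite{Dong,FLS}, concern bounded time intervals.

Here we remove \eqref{rate} and identify the motion. We call $E$ \emph{critical} if $u_E$ satisfies \eqref{mass} and $\partial E\cap\Omega$ is smooth up to $\partial\Omega$, has constant mean curvature, and meets $\partial\Omega$ orthogonally. For $n\le7$ every volume-constrained $L^1$-local perimeter minimizer is critical \cite{Gruter}. We assume that
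\begin{equation}\tag{A}
\text{$\partial\Omega$ is real analytic near $\overline{\partial E_0\cap\Omega}\cap\partial\Omega$,\quad or\quad $E_0$ is of Morse--Bott type.}
\end{equation}
The second alternative means that the kernel of the second variation is the tangent space of a manifold of critical sets (see Section 2). Under (A), the family $\U$ of critical sets near $E_0$ is a finite union of finite-dimensional manifolds, called \emph{strata}. In the Morse--Bott case there is only one. Tangent vectors at $E$ are normal velocities $\phi$ with zero mean on $\Sigma=\overline{\partial E\cap\Omega}$, and we use the metrics
\begin{equation}\label{metric}
\|\phi\|^2:=\int_\Omega|\nabla\zeta_\phi|^2\,dx\ \text{ for (CH)},\qquad \|\phi\|^2:=\frac43\int_\Sigma\phi^2\,d\mathcal H^{n-1}\ \text{ for (AC)},
\end{equation}
where $\int_\Omega\nabla\zeta_\phi\cdot\nabla\varphi=2\int_\Sigma\phi\varphi$ for all $\varphi\in H^1(\Omega)$. An $H^1$ curve $E(s)$ in $\U$ is a \emph{gradient flow of $\F^{(2)}$} if, for a.e.\ $s$, its velocity $V$ is tangent to the stratum through $E(s)$ and
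\begin{equation}\label{flow}
\langle V,\phi\rangle=-d\F^{(2)}[\phi]\quad\text{for every $\phi$ tangent to that stratum.}
\end{equation}

\begin{theorem}\label{main}
Let $n\ge2$ and let $E_0$ be a volume-constrained local perimeter minimizer which is critical and satisfies {\rm(A)}. There is $S>0$ with the following property. Let $u_\e$ solve {\rm(CH)} or {\rm(AC)}, with data satisfying \eqref{mass} and
\begin{equation}\label{data}
u_\e(0)\to u_{E_0}\ \text{ in }L^1(\Omega),\qquad G_\e(u_\e(0))\to\sigma\Per(E_0;\Omega).
\end{equation}
Then every sequence $\e\to0^+$ has a subsequence along which
\begin{gather}
\sup_{0\le s\le S}\|u_\e(s/\e)-u_{E(s)}\|_{L^1}\to0,\label{conv1}\\
\frac{G_\e(u_\e(s/\e))-\sigma\Per(E_0;\Omega)}{\e}\to\F^{(2)}(u_{E(s)})\quad\text{for all }s\in(0,S),\label{conv2}
\end{gather}
where $E(s)$ is a gradient flow of $\F^{(2)}$ in $\U$ with $E(0)=E_0$. In the Morse--Bott case this flow is unique and the whole family converges.
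\end{theorem}

In particular, nothing moves for $t=o(\e^{-1})$, however slowly the energies in \eqref{data} converge. By \eqref{conv2}, the equation turns every recovery sequence for $\F^{(1)}$ into a recovery sequence for $\F^{(2)}$. For minimizing sequences the result is global in time and needs no hypothesis on the minimizers.

\begin{corollary}\label{global}
Let $2\le n\le7$, let $\partial\Omega$ be analytic, and let the data satisfy \eqref{mass} and $G_\e(u_\e(0))\to\min\F^{(1)}$. Then, along a subsequence, $u_\e(s/\e)$ converges in $L^1(\Omega)$, locally uniformly in $s\in[0,\infty)$, to a gradient flow of $\F^{(2)}$ in the set of minimizers of $\F^{(1)}$, and \eqref{conv2} holds for all $s>0$.
\end{corollary}

The time scale cannot be improved.

\begin{theorem}\label{example}
There are a smooth planar domain, a mass $m$ and a set $E_0$ as in Theorem \ref{main} such that, for both equations and all data satisfying \eqref{mass} and \eqref{data}, $E(s)\ne E_0$ for all small $s>0$.
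\end{theorem}

These results rest on a static estimate, in which $E_0$ need not be a minimizer. In Section 2 we embed $E_0$ in a family of smooth sets $E_\xi$, $\xi\in\R^k$, that contains $\U$. We denote by $p(\xi)$ the perimeter of $E_\xi$, by $g(\xi)$ a smooth extension of $\F^{(2)}$ from $\U$ to the whole family, and by $X_i$ the vector field that generates the variation $\partial/\partial\xi_i$. To each $u$ we associate a parameter $\xi(u)$ by matching finitely many moments. We call $u$ \emph{admissible} if $u\in H^2\cap L^6(\Omega)$, $\partial_\nu u=0$ on $\partial\Omega$, and \eqref{mass} holds. With either choice of $D$, set
\[
\Lambda:=D^{1/2}+\e,\qquad \Up:=\Lambda^2+\e^{1/3}\Lambda .
\]

\begin{theorem}\label{static}
Let $n\ge2$ and let $E_0$ be critical. There are $\delta,C>0$ such that if $\e\le\delta$ and $u$ is admissible, with
\[
\|u-u_{E_0}\|_{L^1}\le\delta,\qquad G_\e(u)\le\sigma\Per(E_0;\Omega)+\delta,\qquad D\le\delta,
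\]
then for $\xi=\xi(u)$ and $i=1,\dots,k$,
\begin{gather}
\|u-u_{E_\xi}\|_{L^1}^2+|\nabla p(\xi)|\le C\Lambda,\label{sa}\\
|G_\e(u)-(\sigma p+\e g)(\xi)|\le C\Up,\label{sb}\\
\Big|\int_\Omega(\mu-\bar\mu)X_i\cdot\nabla u\,dx+\partial_i(\sigma p+\e g)(\xi)\Big|\le C\Up.\label{sc}
\end{gather}
If {\rm(A)} holds, then for some $\theta\in(\frac12,\frac23]$ independent of $\e$,
\begin{equation}\label{LS}
|G_\e(u)-\sigma\Per(E_0;\Omega)-\e g(\xi)|\le C(D+\e^2)^{\theta}.
\end{equation}
\end{theorem}

Inequality \eqref{LS} is a \L ojasiewicz--Simon inequality \cite{Simon} whose exponent, constant and neighborhood do not depend on $\e$. Estimate \eqref{sc} says that the second-order development can be differentiated. Taking $D=0$ extends the development of \cite{LM} from minimizers to critical points.

\begin{corollary}\label{critical}
Let $E_0$ be critical and satisfy {\rm(A)}. Let $u_\e$ be critical points of $G_\e$ under \eqref{mass}, with $u_\e\to u_{E_0}$ in $L^1$ and $G_\e(u_\e)\to\sigma\Per(E_0;\Omega)$. Then
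\[
G_\e(u_\e)=\F^{(1)}(u_{E_0})+\e\F^{(2)}(u_{E_0})+o(\e),
\]
and $E_0$ is a critical point of $\F^{(2)}$ on its stratum.
\end{corollary}

The heuristic behind Theorem \ref{main} is the equation $\dot\xi=-\nabla(\sigma p+\e g)(\xi)$ in $\R^k$. Its solutions fall quickly onto the set of minimizers of $p$ and then drift along that set with speed $\e$ (see, e.g., \cite{BPD}). The difficulty is to reduce the partial differential equation to this model. The functions in Theorem \ref{static} may contain stray droplets and folded sheets, and in high dimensions a bound on $D$ is too weak to make the interface a graph. The first variation controls the tilt of the interface but does not see its orientation. We therefore estimate the wrongly oriented part separately, by an integral form of Modica's gradient bound \cite{Modica85} and a stopping-time argument.

Several ingredients come from earlier work. That an inequality between energy and dissipation yields slow motion for unprepared data is an idea of Otto and Reznikoff \cite{OR}, and the passage to the limit is in the spirit of Sandier and Serfaty \cite{SS}. The relative energy is that of Fischer, Laux and Simon \cite{FLS}. Discrepancy bounds and monotonicity formulas for phase fields were developed in \cite{Chen,HT,RS}, and the stopping time is modeled on Allard's Lipschitz approximation \cite{Allard}. The finite-dimensional reduction follows \cite{Simon} (see \cite{CES} for the isoperimetric problem). Estimates along normal lines similar to those in Lemma \ref{poincare} appear in \cite{Dong}. For a sharp interface analogue of Theorem \ref{static} near a ball, see \cite{FZ}.

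The results have limitations. The algebra in Section 3 uses the quartic potential, and singular minimizers in dimensions $n\ge8$ are not covered. If $H_E^2$ is constant on $\U$, as it is for bubbles, the limit in Theorem \ref{main} is stationary, and we do not determine the longer time scale on which motion may occur.

Section 2 contains the geometric setting. In Section 3 we prove the Modica type inequality and bound the wrongly oriented part of the interface. In Section 4 we linearize around $E_\xi$. The theorems are proved in Section 5.

\section{Preliminaries and Main Assumptions}

We write $\nu$ for the outer normal to $\partial\Omega$, and omit the measure from integrals when it is clear. A vector field is \emph{tangential} if $X\cdot\nu=0$ on $\partial\Omega$. Constants $C$ do not depend on $\e$.

Both equations are gradient flows of semiconvex functionals in a Hilbert space. For data in $H^1\cap L^4(\Omega)$ they have unique global solutions, which are continuous in $L^2(\Omega)$, are admissible for a.e.\ $t$, and satisfy $\frac{d}{dt}G_\e(u)=-D$ (see \cite{Brezis}, and \cite{Dong} for (CH) in all dimensions). Set
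\[
\Phi(s):=2s-\tfrac23s^3=\tfrac43s+\tfrac23s(1-s^2),\qquad\text{so that}\quad \Phi'(s)=2(1-s^2),\quad\Phi(\pm1)=\pm\tfrac\sigma2 .
\]
Sequences with $\e\to0$ and bounded energy are bounded in $L^4$ and precompact in $L^3$, and their limits take the values $\pm1$ \cite{Modica87,Sternberg}.

An open set $E\subset\Omega$ is \emph{regular} if $\Sigma=\overline{\partial E\cap\Omega}$ is a smooth compact embedded hypersurface, with $E$ on one side, which meets $\partial\Omega$ orthogonally along $\partial\Sigma=\Sigma\cap\partial\Omega$. The surface $\Sigma$ may be disconnected and $\partial\Sigma$ may be empty. Let $\nu_E$ be the outer normal. Suppose that the mean curvature of $\Sigma$ is the restriction of a smooth function $H$ on $\overline\Omega$. Then $E$ is a critical point of $\mathcal J(F):=\Per(F;\Omega)-\int_FH$, with second variation
\begin{gather*}
Q(\zeta,\phi)=\int_\Sigma\zeta L\phi+\int_{\partial\Sigma}\zeta\,\mathcal B\phi,\\
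L\phi:=-\Delta_\Sigma\phi-(|A_\Sigma|^2+\nu_E\cdot\nabla H)\phi,\qquad \mathcal B\phi:=\partial_\nu\phi-A_{\partial\Omega}(\nu_E,\nu_E)\phi,
\end{gather*}
where $A_\Sigma$ and $A_{\partial\Omega}$ are the second fundamental forms.

Fix a critical set $E_0$. Polynomials are dense in $L^2(\Sigma_0)$ and $H^1(\Sigma_0)$ embeds compactly in $L^2(\Sigma_0)$. Hence there are polynomials $\psi_0=1,\psi_1,\dots,\psi_k$, linearly independent on $\Sigma_0$, such that
\begin{equation}\label{coercive}
Q\text{ is coercive on }\Big\{\phi\in H^1(\Sigma_0):\int_{\Sigma_0}\phi\psi_i=0,\ i=0,\dots,k\Big\}.
\end{equation}
Subtracting constants, we arrange that $\int_\Omega\psi_i=0$ for $i\ge1$. Define
\[
\xi_i(u):=\frac12\int_\Omega(u-u_{E_0})\psi_i,\qquad i=1,\dots,k .
\]

\begin{proposition}\label{reduction}
For small $\xi\in\R^k$ there is a regular set $E_\xi$, unique in a $C^{2,\alpha}$ neighborhood of $E_0$ and smooth in $\xi$, such that $u_{E_\xi}$ satisfies \eqref{mass}, $\xi(u_{E_\xi})=\xi$, and the mean curvature of $\Sigma_\xi$ has the form
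\[
H_\xi=\sum_{l=0}^ka_l(\xi)\psi_l .
\]
Let $p(\xi):=\Per(E_\xi;\Omega)$ and let $\phi_i$ be the outer normal velocity of $\Sigma_\xi$ in the direction $\xi_i$. Then
\begin{equation}\label{phi}
\int_{\Sigma_\xi}\phi_i\psi_l=\delta_{il},\qquad L\phi_i=\sum_{l=0}^k(\partial_ia_l)\psi_l,\qquad\mathcal B\phi_i=0,\qquad\partial_ip=a_i .
\end{equation}
If $\partial\Omega$ is analytic near $\partial\Sigma_0$, then $p$ is analytic.
\end{proposition}

\begin{proof}
Let $d$ be the signed distance from $\partial\Omega$, and let $\chi$ be a cutoff on $\Sigma_0$ that equals $1$ near $\partial\Sigma_0$ and is supported close to it. For $y\in\Sigma_0$ and small $t$ put $x=y+t\nu_{E_0}(y)$ and
\[
\Pi(y,t):=x-\chi(y)\,(d(x)-d(y))\,\nabla d(x).
\]
Then $\Pi(\partial\Sigma_0,t)\subset\partial\Omega$ and $\partial_t\Pi(y,0)$ is transversal to $\Sigma_0$. Thus nearby surfaces are the graphs $\{\Pi(y,t(y))\}$ with $t\in C^{2,\alpha}(\Sigma_0)$. In terms of the normal displacement $\phi$, the conditions on the curvature, the contact angle and the moments have the linearization
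\[
(\phi,a)\mapsto\Big(L\phi-\sum_l a_l\psi_l,\ \mathcal B\phi,\ \Big(\int_{\Sigma_0}\phi\psi_l\Big)_l\Big).
\]
This map is Fredholm of index zero and is injective by \eqref{coercive}. The implicit function theorem and Schauder estimates give $E_\xi$. Differentiating the three conditions gives the first three identities in \eqref{phi}, and $\partial_ip=\int H_\xi\phi_i=a_i$. If $d$ is analytic near $\partial\Sigma_0$, the conditions are analytic maps between Banach spaces, and the analytic implicit function theorem applies.
\end{proof}

We set
\[
g(\xi):=-\tfrac19a_0(\xi)^2,\qquad\U:=\{\xi:\nabla p(\xi)=0\}.
\]
By \eqref{phi}, $\U$ parametrizes the critical sets near $E_0$, and $g=\F^{(2)}$ on $\U$. We say that $E_0$ is of \emph{Morse--Bott type} if $\U$ is a manifold near $0$ whose tangent space is the kernel of the matrix $\partial_{ij}p(0)=Q(\phi_i,\phi_j)$. Hypothesis (A) is used only through the following two facts, valid in a small ball around $0$.
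\begin{itemize}
\item There is $\gamma\in(0,1]$ such that
\begin{equation}\label{Loj}
|p(\xi)-p(0)|\le C|\nabla p(\xi)|^{1+\gamma}.
\end{equation}
\item $\U$ is a finite disjoint union of submanifolds (the strata) such that, whenever $\xi_j\to\xi\in\U$ and $\eta$ is tangent at $\xi$ to the stratum through $\xi$,
\begin{equation}\label{Thom}
\nabla p(\xi_j)\cdot\eta=o(|\nabla p(\xi_j)|).
\end{equation}
\end{itemize}
For analytic $p$ these are the gradient inequality of \L ojasiewicz \cite{Loj} and the existence of a stratification satisfying Thom's condition $a_p$ \cite{Hironaka,KP}. In the Morse--Bott case $p-p(0)$ is a quadratic form in suitable smooth coordinates, so both facts hold with $\gamma=1$ and one stratum.

Finally we fix some auxiliary objects on $\overline\Omega$, smooth in $(x,\xi)$. Let $X_i$ be a tangential field with $X_i\cdot\nu_{E_\xi}=\phi_i$ on $\Sigma_\xi$. Let $Z$ be a tangential field with $|Z|\le1$, with $Z=-\nu_{E_\xi}$ on $\Sigma_\xi$, and with $|Z|=1$ near $\Sigma_\xi$. The flow of $Z$ gives coordinates $(y,z)\in\Sigma_\xi\times(-2r_0,2r_0)$ in a \emph{tube} around $\Sigma_\xi$, in which $Z=\partial_z$ and $|Z|=1$. Extend $z$ smoothly, with the sign of $u_{E_\xi}$ and with $|z|\ge2r_0$ outside the tube. Then
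\begin{equation}\label{Z}
\dv Z=-H_\xi+O(|z|),\qquad\nabla z=Z+O(|z|),
\end{equation}
and the Jacobian of the coordinates is $1+O(|z|)$.

\section{A Modica Type Inequality}

In Sections 3 and 4 we consider a sequence of numbers $\e=\e_j$ and admissible functions $u=u_j$ with
\begin{equation}\label{seq}
\e\to0,\qquad u\to u_{E_0}\text{ in }L^1,\qquad\limsup G_\e(u)\le\sigma\Per(E_0;\Omega),\qquad D\to0 .
\end{equation}
The symbols $O$ and $o$ refer to this sequence. We write $\xi=\xi(u)$, $E=E_\xi$, $\Sigma=\Sigma_\xi$ and $H=H_\xi$. Note that $D$, $\sqrt{\e D}$, $\e\Lambda$ and $\e^{4/3}$ are all at most $\Up$.

We may assume that $u\in C^\infty(\overline\Omega)$. Indeed, for fixed $\e$ one approximates the right-hand side of the monotone Neumann problem $-2\e\Delta u+4u^3/\e+u=\mu+(1+4/\e)u$ by smooth functions, in $H^1$ for (CH) and in $L^2$ for (AC), solves it, and corrects the mass by a constant.

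The first step is an affine change of the unknown that absorbs the shift of the wells caused by $\bar\mu$.

\begin{lemma}\label{normalize}
There are numbers $\kappa=O(1)$, $\alpha=\e\kappa/6$ and $\beta=1+O(\e^2)$ such that, if $u=\alpha+\beta v$, $w:=1-v^2$ and $\e':=\e/\beta$, then
\begin{gather}
-2\e'\Delta v-\frac4{\e'}vw-2\kappa w=f:=\beta^{-2}(\mu-\bar\mu),\label{eq}\\
G_\e(u)=G_{\e'}(v)-\kappa\int_\Omega\big(\Phi(v)-\tfrac43u\big)-\tfrac19\e\kappa^2+O(\e^2).\label{en}
\end{gather}
\end{lemma}

\begin{proof}
For a smooth tangential field $X$, integration by parts gives $|\int\mu X\cdot\nabla u|\le CG_\e(u)$. Moreover
\begin{equation}\label{force}
\Big|\int_\Omega(\mu-\bar\mu)X\cdot\nabla u\Big|\le C\|X\|_{C^1}D^{1/2}.
\end{equation}
For (AC) this is the Cauchy--Schwarz inequality, and for (CH) one first integrates by parts. Since $\int Z\cdot\nabla u\to2\Per(E_0;\Omega)>0$, it follows that $\bar\mu=O(1)$.

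Let $\alpha$ be the small root of $8\alpha(1-4\alpha^2)=\e\bar\mu$, and put $\beta:=(1-3\alpha^2)^{1/2}$ and $\kappa:=6\alpha/\e$. Then $\bar\mu=\frac43\kappa+O(\e^2)$ and
\[
W'(u)-\e\bar\mu=4(u-\alpha-\beta)(u-\alpha+\beta)(u+2\alpha)=-4\beta^3vw-12\alpha\beta^2w .
\]
This gives \eqref{eq}. Integrating it in $v$ and evaluating the constant at $v=0$, we get
\[
G_\e(u)-\bar\mu m=\beta^3\Big(G_{\e'}(v)-\kappa\int_\Omega\Phi(v)\Big)+\e^{-1}(24\alpha^4-4\alpha^2),
\]
which is \eqref{en}.
\end{proof}

Since $\e'=\e+O(\e^3)$, the two parameters are interchangeable in all estimates below, and \emph{we write $\e$ for $\e'$ whenever we work with $v$}. For both equations $\int f^2\le CD$. Set
\[
\rho:=\e|\nabla v|,\qquad e:=\frac{\rho^2+w^2}\e,\qquad T:=eI-2\e\nabla v\otimes\nabla v,\qquad\tau:=\e\nabla v-wZ .
\]
Then $|\nabla\Phi(v)|\le e$. Multiplying \eqref{eq} by $X\cdot\nabla v$ gives
\begin{equation}\label{FV}
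\int_\Omega T:\nabla X+\kappa X\cdot\nabla\Phi(v)=-\int_\Omega fX\cdot\nabla v\qquad\text{for tangential }X .
\end{equation}
We measure the deviation of $v$ from an optimal profile around $\Sigma$ by the densities
\[
\rr:=e-Z\cdot\nabla\Phi(v)=\frac{|\tau|^2+(1-|Z|^2)w^2}\e,\qquad
\kk:=\frac{\rho^2-(\e Z\cdot\nabla v)^2+|\rho^2-w^2|}\e
\]
and by the numbers
\[
J:=\int_\Omega z^2e,\qquad R:=J+\int_\Omega\rr,\qquad K:=\int_\Omega\kk,\qquad M:=|\kappa-a_0(\xi)|+|\nabla p(\xi)| .
\]
The density $\rr$ detects a reversed transition, while $\kk$ does not. By \eqref{phi} and \eqref{Z},
\begin{equation}\label{mismatch}
\|\kappa-H\|_{C^1}\le CM,\qquad|\kappa+\dv Z|\le C(M+|z|).
\end{equation}
For smooth $\varphi$ we have $\int\varphi e=\int\varphi\rr-\int\Phi(v)\dv(\varphi Z)$, and $-\int\Phi(v)\dv(\varphi Z)\to\sigma\int_{\Sigma_0}\varphi$. Taking first $\varphi=1$ and using \eqref{seq} and \eqref{en}, we obtain
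\begin{equation}\label{weak}
e\,dx\stackrel*\rightharpoonup\sigma\mathcal H^{n-1}\lfloor\Sigma_0\ \text{ on }\overline\Omega,\qquad R\to0 .
\end{equation}
Our aim is to prove that $R=O(\Up)$.

For bounded entire solutions of the Allen--Cahn equation, Modica's bound says that $\rho\le w$. The next lemma is an integral version. We write $w_\pm:=\max\{\pm w,0\}$.

\begin{lemma}\label{modica}
Let $q:=(\rho-w_+)_+$. Then
\begin{gather}
\frac1\e\int_{\{|v|>1\}}v^2(\rho^2+w^2)\le C\e D,\label{over}\\
\frac1\e\int_\Omega q^2\le C\e D+C\e^2\int_{\partial\Omega}w_+^2 .\label{q}
\end{gather}
\end{lemma}

\begin{proof}
Testing \eqref{eq} with $vw_-$ gives
\[
\int_{\{|v|>1\}}2\e(3v^2-1)|\nabla v|^2+\frac4\e v^2w^2+2\kappa vw^2=\int_\Omega fvw_- ,
\]
and \eqref{over} follows from Young's inequality. In particular $\e\int|\nabla w_-|^2\le C\e D$.

Where $\nabla v\neq0$, let $N:=\nabla v/|\nabla v|$. Using $\Delta|\nabla v|=|\nabla v||\nabla N|^2+N\cdot\nabla\Delta v$ and \eqref{eq}, we find
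\begin{align*}
\e^2\Delta\rho&=\e^2\rho|\nabla N|^2+(6v^2-2+2\e\kappa v)\rho-\tfrac12\e^2N\cdot\nabla f,\\
-\e^2\Delta w&=2\rho^2-4v^2w-2\e\kappa vw-\e vf .
\end{align*}
The sum factors:
\[
\e^2\Delta(\rho-w)=\e^2\rho|\nabla N|^2+2(\rho+2v^2+\e\kappa v)(\rho-w)-\tfrac12\e^2N\cdot\nabla f-\e vf .
\]
On $\{q>0\}$ we have $\rho-w=q+w_-$ and, for small $\e$, $2(\rho+2v^2+\e\kappa v)\ge1+v^2$. Multiply by $q/\e$ and integrate by parts. (To stay away from $\{\nabla v=0\}$, use $(q-t)_+$ and let $t\to0^+$.) Since $N\cdot\nu=0$ and $\partial_\nu w=0$ on $\partial\Omega$,
\[
\int_\Omega\e|\nabla q|^2+\e\rho q|\nabla N|^2+\frac{1+v^2}\e q^2
\le\int_\Omega\Big(vfq-\e\nabla w_-\cdot\nabla q-\frac\e2f\dv(qN)\Big)+\e\int_{\partial\Omega}q\,\partial_\nu\rho .
\]
As $q\le\rho$, we have $|\dv(qN)|\le|\nabla q|+C(\rho q)^{1/2}|\nabla N|$. Hence the first integral on the right is at most half of the left-hand side plus $C\e D$.

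Differentiating the Neumann condition along $\partial\Omega$ gives $|\partial_\nu\rho|\le C\rho\le C(q+w_+)$. So for any $\eta>0$ the last term is at most
\[
(C\e+\eta)\int_{\partial\Omega}q^2+C_\eta\e^2\int_{\partial\Omega}w_+^2 .
\]
The trace inequality $\int_{\partial\Omega}q^2\le C\int_\Omega(\e|\nabla q|^2+q^2/\e)$ completes the proof.
\end{proof}

We will use \eqref{q} together with the pointwise bound
\begin{equation}\label{disc}
(\rho^2-w^2)_+\le q(\rho+|w|).
\end{equation}
Next we show that few transition points are far from $\Sigma$ or have the wrong orientation.

\begin{proposition}\label{wrong}
Let $A:=\{|v|\le3/4\}$. Then
\begin{enumerate}
\item[\rm(i)] $|A\cap\{|z|\ge r_1\}|=O(\e\Up)$ for every fixed $r_1>0$;
\item[\rm(ii)] $|A\cap\{Z\cdot\nabla v\le0\}|=O(\e(\Up+K))$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: The error measure.} Write \eqref{eq} as $v-\e^2\Delta v=b(v)+\e f/2$, where $b(s):=s+(2s+\e\kappa)(1-s^2)$. Let $\bar v$ be the truncation of $v$ to $[-1,1]$. Split $v=v_0+v_1$, where $v_0-\e^2\Delta v_0=b(\bar v)$ with Neumann conditions. By elliptic estimates, $v_0$ is bounded in $C^{1,1/2}$ after dilation by $1/\e$. Since $|b(v)-b(\bar v)|\le C|v|w_-$, \eqref{over} gives $\int v_1^2+\e^2|\nabla v_1|^2\le C\e^2D$.

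Let $\omega$ be the measure on $\Omega$ with density
\[
\omega_f+\e^{-3/2}q^2+\e^{-1}(v_1^2+\e^2|\nabla v_1|^2),
\]
where $\omega_f:=f^2+|\nabla f|^2$ for (CH) and $\omega_f:=f^2/\e$ for (AC). By \eqref{q} its mass is $O(D+\e^{3/2})=O(\Up)$. In case (ii) we add $\kk$ to the density.

Let $A'$ be the set to be estimated. If the claim fails, then along a subsequence $\omega(\Omega)=o(|A'|/\e)$, and we can choose $\eta=\eta_j\to0$ with
\begin{equation}\label{eta}
\omega(\Omega)/\eta=o(|A'|/\e).
\end{equation}
Since $e\ge c/\e$ on $A$, the quotient $|A'|/\e$ is bounded.

\textbf{Step 2: Monotonicity.} Reflect evenly across $\partial\Omega$ in Fermi coordinates. On the double of $\Omega$ the metric and the field $Z$ are Lipschitz, the double of $\Sigma_0$ is of class $C^1$, and \eqref{FV} holds for all Lipschitz fields. Around each $x\in\overline\Omega$ we have coordinates $y$, on a ball of fixed size, in which $x=0$ and the metric is $\delta_{ij}+O(|y|)$ with bounded derivatives. The coordinate balls $B_r$ are comparable with the sets $\Omega\cap B(x,r)$.

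Fix a smooth nonincreasing $\varphi$ with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$, and set
\[
\Theta(r):=r^{1-n}\int\varphi(|y|/r)\,e,\qquad\mathfrak m(r):=r^{1-n}\int_{B_r}e,\qquad\theta_0:=\sigma\int_{\R^{n-1}}\varphi(|y'|)\,dy' .
\]
Suppose that $\omega(B(x,r))\le r^{n-1}$ for all $r\ge\underline r$, where $\underline r\ge\e$. For $X=\varphi(|y|/r)\,y$, a direct computation gives
\[
r\Theta'(r)\ge I(r)-r^{1-n}\int T:\nabla X-r^{1-n}\int_{B_r}\frac{(\rho^2-w^2)_+}\e-Cr\,\mathfrak m(r),
\]
where the last term accounts for the metric and
\[
I(r):=2\e r^{-n}\int|\varphi'(|y|/r)|\,\frac{(y\cdot\nabla v)^2}{|y|}\ge0 .
\]
For $r\geq\underline r$, by \eqref{disc}, the discrepancy term is at most $C\e^{1/4}\mathfrak m^{1/2}$. We express $\int T:\nabla X$ by \eqref{FV}. After multiplication by $r^{1-n}$, the term with $\kappa$ is at most $Cr\mathfrak m$, and for (AC) the term with $f$ is at most $Cr\mathfrak m^{1/2}$. For (CH) we integrate by parts and use $\int_{B_r}v^2\le\int_{B_r}(2+w^2)\le Cr^n(1+\mathfrak m)$, which bounds that term by $Cr^{1/2}(1+\mathfrak m)$. Altogether,
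\[
r\Theta'(r)\ge I(r)-Cr^{1/4}(1+\mathfrak m(r)).
\]
Since $\mathfrak m(r)\le2^{n-1}\Theta(2r)$, integration up to a radius $r_*$ gives $\sup\mathfrak m\le C(r_*)+Cr_*^{1/4}\sup\mathfrak m$, with suprema over $[\underline r,r_*]$. Fixing $r_*$ small, we conclude that
\begin{equation}\label{mono}
\mathfrak m(r)\le C,\qquad r\Theta'(r)\ge I(r)-Cr^{1/4}\qquad\text{for }\underline r\le r\le r_* .
\end{equation}

\textbf{Step 3: A good point.} Call $x$ \emph{good} if $\omega(B(x,r))<\eta r^{n-1}$ for all $r\ge\e$, and $v_1^2+\e^2|\nabla v_1|^2\le\eta$ at $x$. The second condition fails on a set of measure at most $\e\,\omega(\Omega)/\eta$. If the first fails, let $r(x)$ be the largest radius at which it does. By \eqref{eta}, $r(x)\to0$ uniformly. By \eqref{mono},
\[
\int_{B(x,5r(x))}e\le Cr(x)^{n-1}\le C\eta^{-1}\omega(B(x,r(x))).
\]
By Vitali's covering lemma, these points carry energy at most $C\omega(\Omega)/\eta$. Hence the points of $A$ that are not good have measure at most $C\e\,\omega(\Omega)/\eta=o(|A'|)$. We can therefore choose good points $x_j\in A'$. Center the coordinates at $x_j$, and pass to a subsequence along which the points and the coordinates converge, say $x_j\to x_\infty$.

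\textbf{Step 4: Proof of (i).} The functions $v_1(\e y)$ tend to zero in $H^1_{\rm loc}$, and their values and gradients at $0$ tend to zero. So, along a subsequence, $v(\e y)\to\tilde v$ in $H^1_{\rm loc}(\R^n)$, with $\tilde v\in C^1$ and $|\tilde v(0)|\le3/4$. Thus $\liminf\Theta(\e)>0$. By \eqref{mono}, $\liminf\Theta(r)>0$ for all small fixed $r$. Then \eqref{weak} forces $x_\infty\in\Sigma_0$. In case (i) this is a contradiction.

\textbf{Step 5: Proof of (ii).} Now $Z(x_j)$ converges to a unit vector $\mathbf e$, and $\mathbf e\cdot\nabla\tilde v(0)\le0$. Since $\omega$ includes $\kk$, the limit $\tilde v$ depends only on $\mathbf e\cdot y$ and satisfies $|\nabla\tilde v|=|1-\tilde v^2|$. Hence $\tilde v=\tanh(c-\mathbf e\cdot y)$. Consider the signed density
\[
\Theta^\Phi(r):=r^{1-n}\int\varphi(|y|/r)\,\mathbf e\cdot\nabla\Phi(v)\,dy .
\]
By the form of $\tilde v$, by \eqref{weak}, and because $\Phi(v)\to\frac43u_{E_0}$,
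\[
\lim_{\ell\to\infty}\lim_j\Theta^\Phi(\ell\e)=-\theta_0,\qquad\liminf_{\ell\to\infty}\liminf_j\Theta(\ell\e)\ge\theta_0,\qquad
\lim_{r\to0}\lim_j\Theta^\Phi(r)=\lim_{r\to0}\lim_j\Theta(r)=\theta_0 .
\]
By continuity there are radii $r_j\to0$ with $r_j/\e\to\infty$ and $\Theta^\Phi(r_j)=\theta_0/2$. Integrating \eqref{mono} between $\ell\e$ and $r$ shows that $\int_{r_j/t}^{tr_j}I(r)\,dr/r\to0$ for every fixed $t>1$.

The functions $\hat v(y):=v(r_jy)$ have locally bounded energy with parameter $\hat\e:=\e/r_j\to0$. So a subsequence of $\Phi(\hat v)$ converges in $L^1_{\rm loc}$ to a $BV_{\rm loc}$ function with values $\pm\sigma/2$. The estimate for $I$ says that $\hat\e(y\cdot\nabla\hat v)^2\to0$ in $L^1_{\rm loc}(\R^n\setminus\{0\})$, so the limit is homogeneous of degree zero. Since $x_j$ is good and $\omega$ includes $\kk$, the limit depends only on $\mathbf e\cdot y$. It is therefore constant or equal to $\pm\frac\sigma2\sgn(\mathbf e\cdot y)$. Then $\Theta^\Phi(r_j)$ tends to $0$ or $\pm\theta_0$, a contradiction.
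\end{proof}

We now pass from $A$ to all of $\Omega$.

\begin{corollary}\label{tails}
For every fixed $r_1>0$,
\begin{equation}\label{far}
\int_{\{|z|\ge r_1\}}e=O(\Up+\e R).
\end{equation}
Moreover,
\begin{equation}\label{oriented}
\int_\Omega\rr=O\big(K+\Up+\e M+\e R^{1/2}\big).
\end{equation}
\end{corollary}

\begin{proof}
Test \eqref{eq} with $\chi vw$, where $\chi$ is smooth:
\begin{equation}\label{vert}
\frac2\e\int_\Omega\chi\big[(3v^2-1)\rho^2+2v^2w^2\big]=\int_\Omega2\e vw\nabla v\cdot\nabla\chi-2\kappa\chi vw^2-f\chi vw .
\end{equation}
By \eqref{over}, the term with $f$ is $O(\sqrt{\e D})$, and the set $\{|v|>1\}$ contributes $O(\Up)$ to every integral below.

Take $0\le\chi\le1$ equal to $1$ on $\{|z|\ge r_1\}$ and to $0$ on $\{|z|\le r_1/2\}$. The right-hand side of \eqref{vert} is $O(\e R+\Up)$. Outside $A$ the integrand on the left is at least $\chi e$. On $A$ it is at least $-2\chi e$, and
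\begin{equation}\label{onA}
\rr\le2e\le C(1+q^2)/\e\quad\text{on }A .
\end{equation}
Proposition \ref{wrong}(i) and \eqref{q} give \eqref{far}.

Now take $\chi=1$. Exchanging $\rho^2$ and $w^2$ costs $O(K+\Up)$, so
\[
\int_\Omega(5v^2-1)e=-2\kappa\int_\Omega vw^2+O(K+\Up).
\]
Since $(5v^2-1)\nabla\Phi(v)=-2\nabla(vw^2)$, it follows from \eqref{mismatch} that
\[
\int_\Omega(5v^2-1)\rr=-2\int_\Omega(\kappa+\dv Z)vw^2+O(K+\Up)=O\big(K+\Up+\e M+\e R^{1/2}\big).
\]
As $5v^2-1\ge1$ outside $A$, it remains to bound $\int_A\rr$. At points of $A$ where $t:=\e Z\cdot\nabla v>0$,
\[
\e\rr=\rho^2-t^2+(w-t)^2\le\rho^2-t^2+|w^2-t^2|\le2\e\kk .
\]
On the rest of $A$ we use \eqref{onA}, \eqref{q} and Proposition \ref{wrong}(ii).
\end{proof}

\section{A Linearized Problem}

Define
\[
\Psi:=\Phi(v)-\tfrac43u_E,\qquad h(y):=\frac1\sigma\int_{-r_0}^{r_0}\Psi(y,z)\,dz,\qquad
\|h\|_*:=\sup_{\|\zeta\|_{C^2(\Sigma)}\le1}\int_\Sigma h\zeta .
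\]
The function $h$ is the mean outward displacement of the interface over $y\in\Sigma$. We first record some consequences of the definition of $R$.

\begin{lemma}\label{basic}
We have
\begin{gather}
\int_\Omega|z||\Psi|+\int_\Sigma|\Psi(y,\pm r_0)|\le CJ,\qquad\int_\Omega|\Psi|\le CJ^{1/2},\label{b1}\\
\int_{\partial\Omega}|z||\Psi|\le CR,\qquad\int_{\partial\Omega}w_+^2\le C(\e+R^{1/2}),\label{b2}\\
\int_\Omega\psi\Psi=\sigma\int_\Sigma\psi h+O(\|\psi\|_{C^1}J)\quad\text{for }\psi\in C^1(\overline\Omega),\label{b3}\\
\sigma\int_\Sigma\psi_ih=-\tfrac29\e\kappa\,\delta_{i0}+O(J+\Up),\qquad i=0,\dots,k.\label{b4}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\Psi|\le Cw^2$ where $vu_E\ge0$, and for large $j$ this holds on at least half of each component of $\{|z|>r_0/2\}$. Off $\Sigma$ we have $|\nabla\Psi|\le e$. By the Poincar\'e and trace inequalities, the $L^1$ norms of $\Psi$ on $\{|z|>r_0/2\}$ and on $\{z=\pm r_0\}$ are at most $CJ$. For $0<z<r_0$ we have $|\Psi(y,z)|\le|\Psi(y,r_0)|+\int_z^{r_0}e$, and similarly for $z<0$. Integrating gives \eqref{b1}, and \eqref{b3} follows.

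Extend $\nu$ smoothly to $\overline\Omega$ and set $\mathbf n:=\nu-(\nu\cdot Z)Z$. Then $\mathbf n=\nu$ on $\partial\Omega$, $\mathbf n\cdot\nabla z=O(|z|)$, and $\e|\mathbf n\cdot\nabla v|\le C(|\tau|+|z||w|)$. Applying the divergence theorem to $|z||\Psi|\mathbf n$ and to $w_+^2\mathbf n$ gives \eqref{b2}.

Finally, $\int\psi_i(u-u_E)=0$ by the choice of $\xi$, and $\Psi=\frac43(v-u_E)+\frac23vw$. Hence
\[
\int_\Omega\psi_i\Psi=-\tfrac43\alpha\,\delta_{i0}+\tfrac23\int_\Omega\psi_ivw+O(\e^2).
\]
Testing \eqref{eq} with $\psi_i$ shows that $\int\psi_ivw=O(\e^{3/2}+\e\Lambda)=O(\Up)$. Together with \eqref{b3} this proves \eqref{b4}.
\end{proof}

Let $\chi_-$ be the characteristic function of $\{vu_E<0\}$. Then
\begin{equation}\label{chi}
|v-u_E|\le|w|+2\chi_-,\qquad\chi_-\le C(|\Psi|+w^2).
\end{equation}

\begin{lemma}\label{poincare}
There is $C$ such that, for all $r_1\in(0,r_0)$ and $\eta>0$,
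\[
\int_\Omega\min\{z^2,r_1^2\}\,e\le(Cr_1^2+\eta)R+C_\eta\big(\|h\|_*^2+\e^2\big).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $a(z):=\min\{z^2,r_1^2\}$. The region $|z|\ge r_0$ contributes at most $Cr_1^2J$. For $y\in\Sigma$ set
\[
\varrho(y):=\int_{-r_0}^{r_0}(\rr+z^2e)\,dz+|\Psi(y,r_0)|+|\Psi(y,-r_0)| .
\]
Then $\int_\Sigma\varrho\le CR$. Since $e=\rr+\partial_z\Phi(v)$, we have $\int_{-r_0}^{r_0}e\,dz\le\sigma+\varrho$. So the lines with $\varrho>1/10$ contribute at most $Cr_1^2R$.

On a line with $\varrho\le1/10$, the function $\Phi(v)$ vanishes at some $z_0$, and it never decreases by more than $1/10$. Therefore $|\Phi(v)-\frac43\sgn(z-z_0)|\le Cw^2$. It follows that $|h(y)+z_0|\le C\e$ and, integrating by parts,
\[
\int ae\,dz\le r_1^2\varrho+\int a\,\partial_z\Phi(v)\,dz\le2r_1^2\varrho+\sigma z_0^2+C\e\int|z|e\,dz .
\]
Integrating over $y$, we get
\begin{equation}\label{p1}
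\int_\Omega ae\le Cr_1^2R+C\e R^{1/2}+C\e^2+C\int_\Sigma\min\{h^2,1\}.
\end{equation}

\textbf{Step 2.} The coordinate fields $\partial_{y}$ satisfy $\partial_y\cdot Z=O(|z|)$, so $|\partial_y\Phi(v)|\le C|w|(|\tau|+|z||w|)/\e$. Hence $|\nabla h|\le C(\varrho^{1/2}+\varrho)$.

Cover $\Sigma$, with bounded overlap, by coordinate cubes $U$ of side $\ell$, and let $h_U$ be the mean of $h$ on $U$. The Riesz potential estimate gives $|h-h_U|\le h_1+h_2$ on $U$, with
\[
\int_Uh_1^2\le C\ell^2\int_U\varrho,\qquad\int_Uh_2\le C\ell\int_U\varrho .
\]
Since $\min\{h^2,1\}\le3(h_U^2+h_1^2+h_2)$, we obtain $\int_\Sigma\min\{h^2,1\}\le C\ell R+C_\ell\|h\|_{L^1}^2$. By the compactness of $W^{1,1}(\Sigma)$ in $L^1(\Sigma)$, for every $t>0$ we have $\|h\|_{L^1}\le t\|\nabla h\|_{L^1}+C_t\|h\|_*$, and $\|\nabla h\|_{L^1}\le CR^{1/2}$. Choose $\ell$ and then $t$ small, and insert the result in \eqref{p1}.
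\end{proof}

The next lemma says that $h$ solves the Jacobi equation up to quadratic errors.

\begin{lemma}\label{linear}
Let $X$ be tangential, let $\phi:=X\cdot\nu_E$ on $\Sigma$, and assume that $\mathcal B\phi=0$. Then
\begin{equation}\label{jacobi}
-\int_\Omega fX\cdot\nabla v=\sigma\int_\Sigma(H-\kappa)\phi+\sigma\int_\Sigma hL\phi+O\big(\|X\|_{C^3}(R+K+MR^{1/2})\big).
\end{equation}
Consequently,
\begin{equation}\label{low}
\|h\|_*+M=O(\Lambda+R+K).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Write $\Phi$ for $\Phi(v)$. From $\e\nabla v=wZ+\tau$ we get
\[
2\e\nabla v\otimes\nabla v=Z\otimes\nabla\Phi+\nabla\Phi\otimes Z-\frac{2w^2}\e Z\otimes Z+\frac2\e\tau\otimes\tau .
\]
Both $e$ and $2w^2/\e$ equal $Z\cdot\nabla\Phi+O(\rr+\kk)$. Therefore
\begin{equation}\label{Y}
\int_\Omega T:\nabla X+HX\cdot\nabla\Phi=\int_\Omega Y\cdot\nabla\Phi+O(R+K),
\end{equation}
where
\[
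Y:=(\dv X+Z\cdot\nabla X\,Z)Z-(\nabla X+\nabla X^T)Z+HX .
\]

To identify $Y$, let $F$ be a smooth set close to $E$. Expanding $\nu_F\otimes\nu_F$ around $Z\otimes Z$ in the same way, we see that the first variation of $\mathcal J$ at $F$ in the direction $X$ is
\[
\int_{\partial F\cap\Omega}\big(-Y\cdot\nu_F+O(|\nu_F+Z|^2)\big)=-\int_F\dv Y+\int_{\partial F\cap\partial\Omega}Y\cdot\nu+O(\sup|\nu_F+Z|^2).
\]
For $F=E$ this gives $\int_\Sigma Y\cdot\nu_E=0$. Differentiating along a deformation of $E$ with arbitrary normal velocity $\zeta$ gives
\[
Q(\zeta,\phi)=-\int_\Sigma\zeta\dv Y+\int_{\partial\Sigma}\zeta\,Y\cdot\nu .
\]
Thus $\dv Y=-L\phi$ on $\Sigma$ and $Y\cdot\nu=\mathcal B\phi=0$ on $\partial\Sigma$. In particular $Y\cdot\nu=O(|z|)$ on $\partial\Omega$. By \eqref{b2} and \eqref{b3},
\[
\int_\Omega Y\cdot\nabla\Phi=-\int_\Omega\Psi\dv Y+\int_{\partial\Omega}\Psi\,Y\cdot\nu=\sigma\int_\Sigma hL\phi+O(R).
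\]
By \eqref{mismatch} and \eqref{b1},
\[
\int_\Omega(\kappa-H)X\cdot\nabla\Phi=\sigma\int_\Sigma(H-\kappa)\phi+O(MR^{1/2}).
\]
Combining these with \eqref{FV} and \eqref{Y} proves \eqref{jacobi}.

\textbf{Step 2.} The left-hand side of \eqref{jacobi} is $O(\Lambda)$ by \eqref{force}. Let $\|\zeta\|_{C^2}\le1$. Property \eqref{coercive} persists for small $\xi$. So there are $\phi$, bounded in $C^3$, and bounded numbers $c_l$ with
\[
L\phi=\zeta+\sum_lc_l\psi_l,\qquad\mathcal B\phi=0,\qquad\int_\Sigma\phi\psi_l=0\quad(l=0,\dots,k).
\]
Take $X=-\phi(y)Z$, cut off in $z$. Since $H-\kappa$ is a combination of the $\psi_l$, \eqref{jacobi} and \eqref{b4} give $\|h\|_*=O(\Lambda+R+K+MR^{1/2})$.

Next, for $i=0,\dots,k$, take $\phi$ supported away from $\partial\Sigma$ with $\int\phi\psi_l=\delta_{il}$. Then \eqref{jacobi} gives the same bound for $M$. As $R\to0$, \eqref{low} follows.
\end{proof}

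The last ingredient is a Caccioppoli inequality.

\begin{lemma}\label{cacc}
We have $K=O\big((JR)^{1/2}+R^{3/2}+\Lambda R^{1/2}+\e R^{1/4}+\Up\big)$.
\end{lemma}

\begin{proof}
Use \eqref{FV} with $X=zZ$. The exterior of the tube contributes $O(J)$ to the left-hand side and to $K$. In the tube, $\nabla z-Z$ is orthogonal to $Z$ and is $O(|z|)$. Hence
\[
T:(Z\otimes\nabla z)=e-2\e(Z\cdot\nabla v)^2+O(|z||\nabla v||\tau|)\ge\kk-\frac2\e(\rho^2-w^2)_+-C|z||\nabla v||\tau| .
\]
Since $|Z|=1$ there,
\[
T:\nabla Z+\kappa Z\cdot\nabla\Phi(v)=(\kappa+\dv Z)e-\kappa\rr+O(|\nabla v||\tau|).
\]
By \eqref{mismatch}, the bound $\rr\le2e$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{c1}
K\le C(JR)^{1/2}+CMR^{1/2}+\frac2\e\int_\Omega(\rho^2-w^2)_++\Big|\int_\Omega fzZ\cdot\nabla v\Big| .
\end{equation}
By \eqref{disc}, \eqref{q} and \eqref{b2}, the third term is $O(\sqrt{\e D}+\e^{3/2}+\e R^{1/4})$.

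For (AC) the last term is $O((DJ)^{1/2})$. For (CH), since $z=0$ on $\Sigma$, it equals $|\int(v-u_E)\dv(fzZ)|$. By \eqref{chi} this is at most
\[
C\sqrt{\e D}+C\int_\Omega\chi_-\,(|f|+|z||\nabla f|).
\]
In the tube we have $\int_\Sigma\sup_zf^2\le CD$ and $(\int\chi_-\,dz)^2\le4\int|z|\chi_-\,dz$. So the last integral is at most $C(D\int_\Omega|z|\chi_-)^{1/2}\le C(D(J+\e))^{1/2}$.

Finally, insert \eqref{low} in \eqref{c1} and absorb the term $KR^{1/2}$.
\end{proof}

\section{Proofs of Main Theorems}

\begin{proof}[Proof of Theorem \ref{static}]
Arguing by contradiction, it suffices to prove the estimates along every sequence satisfying \eqref{seq}.

\textbf{Step 1: $R=O(\Up)$.} Otherwise $\Up=o(R)$ along a subsequence. Then $\Lambda=o(R^{1/2})$ and $\e=o(R^{3/4})$, and Lemma \ref{cacc} gives
\begin{equation}\label{Ksmall}
K=O((JR)^{1/2})+o(R).
\end{equation}
In particular $K=O(R)$, so $\|h\|_*+M=o(R^{1/2})$ by \eqref{low}. Lemma \ref{poincare} and \eqref{far} now give $\limsup J/R\le Cr_1^2+\eta$ for all $r_1$ and $\eta$. Thus $J=o(R)$. By \eqref{Ksmall}, $K=o(R)$, and by \eqref{oriented}, $\int\rr=o(R)$. Hence $R=o(R)$, which is absurd.

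\textbf{Step 2: The estimates.} By Step 1, Lemma \ref{cacc} and \eqref{low},
\[
R+K=O(\Up),\qquad M=O(\Lambda),\qquad MR^{1/2}=O(\Up).
\]
Together with \eqref{chi} and \eqref{b1}, this gives \eqref{sa}. By \eqref{Z} and \eqref{b1},
\[
\int_\Omega e=\int_\Omega\rr+\sigma p(\xi)-\int_\Omega\Psi\dv Z=\sigma p(\xi)+\int_\Omega H\Psi+O(R).
\]
Since $\int(\Phi(v)-\frac43u)=\int\Psi$, \eqref{en} becomes
\[
G_\e(u)=\sigma p(\xi)-\tfrac19\e\kappa^2+\int_\Omega(H-\kappa)\Psi+O(\Up)=\sigma p(\xi)+\e g(\xi)+O(\Up),
\]
which is \eqref{sb}. Next apply \eqref{jacobi} to $X_i$. By \eqref{phi} and \eqref{b4},
\[
-\int_\Omega fX_i\cdot\nabla v=\sigma a_i-\tfrac29\e\kappa\,\partial_ia_0+O(\Up)=\partial_i(\sigma p+\e g)(\xi)+O(\Up).
\]
As $(\mu-\bar\mu)\nabla u=\beta^3f\nabla v$, this is \eqref{sc}. Since $\Up\le2\Lambda^{4/3}$, inequality \eqref{LS} follows from \eqref{sa}, \eqref{sb} and \eqref{Loj}, with $\theta=\min\{\frac23,\frac{1+\gamma}2\}$.

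For later use we add one estimate to the conclusion of the theorem. Since $1-u^2=\beta^2w+O(\e(1+|v|))$ and $R+\e=O(\Lambda)$,
\begin{equation}\label{sd}
\frac1\e\int_\Omega|\e\nabla u-(1-u^2)Z|^2\le C\Lambda .
\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta$ as in Theorem \ref{static}. Shrink it so that \eqref{Loj} and \eqref{Thom} apply, and so that $u_{E_0}$ minimizes $\F^{(1)}$ under \eqref{mass} in the closed $L^1$ ball of radius $\delta$. Let $T_\e\le\infty$ be the first time at which $\|u_\e-u_{E_0}\|_{L^1}=\delta$, and set
\[
\mathcal E(t):=G_\e(u_\e(t))-\sigma\Per(E_0;\Omega).
\]
This function is nonincreasing. By \eqref{data}, compactness and the first-order $\Gamma$-$\liminf$ inequality, $\sup_{t<T_\e}|\mathcal E(t)|\to0$.

Let $\mathrm d(u,u')$ be $\|u-u'\|_{(H^1)'}$ for (CH) and $\|\Phi(u)-\Phi(u')\|_{L^1}$ for (AC). In both cases the equation gives
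\begin{equation}\label{length}
\mathrm d(u_\e(t),u_\e(t'))\le C\int_t^{t'}D^{1/2}.
\end{equation}

\textbf{Step 1: Relaxation.} By \eqref{LS} there are $C_0,c>0$ such that, for a.e.\ $t<T_\e$,
\begin{equation}\label{ode}
-\mathcal E'=D\ge c|\mathcal E|^{1/\theta}\qquad\text{whenever }|\mathcal E|\ge C_0\e .
\end{equation}
(If $D>\delta$ this holds because $\mathcal E$ is small.) Split $[0,T_\e)$ into three consecutive, possibly empty, intervals $I_1,I_2,I_3$, on which $\mathcal E>C_0\e$, $|\mathcal E|\le C_0\e$ and $\mathcal E<-C_0\e$. Since $\frac12<\theta<1$, integrating \eqref{ode} gives
\[
|I_1|+|I_3|\le C\e^{1-1/\theta}=o(\e^{-1}),\qquad
\int_{I_1\cup I_3}D^{1/2}\le C\int_{I_1\cup I_3}\frac{-\mathcal E'}{|\mathcal E|^{1/(2\theta)}}\le C\sup|\mathcal E|^{1-\frac1{2\theta}}\to0 .
\]
Also $\int_{I_2}D\le2C_0\e$. By \eqref{length},
\begin{equation}\label{holder}
\mathrm d(u_\e(t),u_\e(t'))\le C(\e|t-t'|)^{1/2}+o(1)\qquad\text{for }t,t'\le T_\e,
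\end{equation}
with $C$ independent of the data. The functions $u_F$ with $\Per(F;\Omega)\le\Per(E_0;\Omega)$ and $\|u_F-u_{E_0}\|_{L^1}=\delta$ form a compact set, which has positive $\mathrm d$-distance from $u_{E_0}$. Hence there is $S>0$ with $T_\e>2S/\e$ for all small $\e$.

From now on we use the time $s=\e t$. Fix $s_0\in(0,S)$. For small $\e$ the interval $[s_0/\e,S/\e]$ lies in $I_2$, so
\begin{equation}\label{L2}
\int_{s_0}^S(\Lambda/\e)^2\,ds\le C,
\end{equation}
with $C$ independent of $s_0$. The times in $(s_0,S)$ with $D>\delta$ have measure $O(\e^2)$. We call the remaining times \emph{regular}.

\textbf{Step 2: Compactness.} By \eqref{holder}, compactness of sequences with bounded energy, and the Arzel\`a--Ascoli argument, a subsequence of $u_\e$ converges in $L^3(\Omega)$, uniformly on $[0,S]$, to a continuous curve $u(s)$. So $\xi_\e:=\xi(u_\e)$ converges uniformly to $\xi:=\xi(u)$. By \eqref{sa} and \eqref{L2}, $u(s)=u_{E_{\xi(s)}}$ and $\xi(s)\in\U$ for a.e.\ $s$, and so for all $s$. This is \eqref{conv1}. Since $|\xi(s)-\xi(s')|\le C\,\mathrm d(u(s),u(s'))$, \eqref{length} and \eqref{L2} show that $\xi\in H^1(0,S)$. The normal velocity of $E(s):=E_{\xi(s)}$ is $V=\sum\dot\xi_i\phi_i$.

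By \eqref{LS} and \eqref{L2}, $\mathcal E/\e\to g(\xi)$ in measure. The functions $\mathcal E/\e$ are monotone and the limit is continuous, so \eqref{conv2} follows.

\textbf{Step 3: The metric.} By \eqref{force} and \eqref{L2}, the functions
\[
N_i^\e:=\frac1\e\int_\Omega(\mu-\bar\mu)X_i\cdot\nabla u_\e,
\]
with $X_i$ evaluated at $\xi_\e(s)$, are bounded in $L^2(s_0,S)$. We claim that $N_i^\e\rightharpoonup\langle V,\phi_i\rangle$.

For (CH), the functions $\zeta_\e:=(\mu-\bar\mu)/\e$ are bounded in $L^2((s_0,S);H^1(\Omega))$ and $\partial_su_\e=\Delta\zeta_\e$. Since $\frac d{ds}\int u\varphi=2\int_\Sigma V\varphi$, their weak limit is $-\zeta_V$, normalized to have zero mean. Hence
\[
N_i^\e=-\int_\Omega u_\e\dv(\zeta_\e X_i)\rightharpoonup\int_\Omega u\dv(\zeta_VX_i)=2\int_\Sigma\zeta_V\phi_i=\langle V,\phi_i\rangle .
\]
For (AC), $N_i^\e=-\int\partial_su_\e\,X_i\cdot\e\nabla u_\e$ and $\|\partial_su_\e\|_{L^2}=\e^{-3/2}D^{1/2}$. By \eqref{sd}, at regular times,
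\[
N_i^\e=-\frac12\int_\Omega\partial_s\Phi(u_\e)\,X_i\cdot Z+O(\Lambda^{3/2}/\e).
\]
At the other times the error is $O(\Lambda/\e)$. By \eqref{L2} the error tends to zero in $L^1(s_0,S)$. The measures $\partial_s\Phi(u_\e)$ are bounded and converge weakly to $\sigma V\,d\mathcal H^{n-1}ds$, and $X_i\cdot Z=-\phi_i$ on $\Sigma$. So the limit is $\frac\sigma2\int_\Sigma V\phi_i=\langle V,\phi_i\rangle$, as claimed.

\textbf{Step 4: The equation.} Let $\eta(s)\in\R^k$ be bounded, measurable and tangent to the stratum through $\xi(s)$. By \eqref{sc}, at regular times,
\[
N^\e\cdot\eta+\nabla g(\xi_\e)\cdot\eta=-\frac\sigma\e\nabla p(\xi_\e)\cdot\eta+O(\Lambda^{4/3}/\e).
\]
By \eqref{sa} and \eqref{Thom}, the first term on the right is $\Lambda/\e$ times a bounded function that tends to zero pointwise. By \eqref{L2}, the integral of the right-hand side over the regular times tends to zero. The left-hand side is bounded in $L^2$, so the other times are negligible. Therefore
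\[
\int_{s_0}^S\Big(\Big\langle V,\sum_i\eta_i\phi_i\Big\rangle+\nabla g(\xi)\cdot\eta\Big)\,ds=0,
\]
which gives \eqref{flow}. Finally, $\dot\xi(s)$ is tangent to a stratum $\mathcal S$ at every point of differentiability that is a non-isolated point of $\xi^{-1}(\mathcal S)$, and so a.e.\ in $\xi^{-1}(\mathcal S)$. In the Morse--Bott case \eqref{flow} is a smooth ordinary differential equation on $\U$, and the limit is unique.
\end{proof}

\begin{remark}
In the Morse--Bott case \eqref{sa} and \eqref{sb} give $\mathcal E\le C(D+\e^{2/3})$. Hence $\mathcal E(t)\le|\mathcal E(0)|e^{-t/C}+C\e^{2/3}$, so the initial relaxation is exponential, at a rate independent of $\e$.
\end{remark}

\begin{remark}
Suppose that $u_\e$ converges in $L^1$ and in energy, uniformly on bounded time intervals, to a sharp interface evolution, and that this evolution converges in $L^1$ and in perimeter to a set $E_0$ as in Theorem \ref{main}. Restart the equation at times that tend to infinity slowly. Theorem \ref{main} then shows that the sharp interface limit is uniform on $[0,t_\e]$ whenever $\e t_\e\to0$. By Theorem \ref{example} it can fail at times of order $\e^{-1}$.
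\end{remark}

\begin{proof}[Proof of Corollary \ref{global}]
The set of minimizers of $\F^{(1)}$ is compact in $L^1$, and each minimizer is critical and satisfies (A). Cover this set by finitely many of the open balls given by Theorem \ref{static}. Since the energy decreases, for small $\e$ the whole trajectory stays in their union. So \eqref{ode}, \eqref{holder} and \eqref{L2} hold with $T_\e=\infty$ and every finite $S$. Steps 2--4 above apply on each time interval during which the limit stays in one of the balls.
\end{proof}

\begin{proof}[Proof of Corollary \ref{critical}]
Here $D=0$ and $\xi_\e:=\xi(u_\e)\to0$. The expansion follows from \eqref{LS}, since $2\theta>1$. By \eqref{sc}, $\sigma\nabla p(\xi_\e)/\e\to-\nabla g(0)$. By \eqref{Thom}, $\nabla g(0)$ is orthogonal to the stratum through $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
\textbf{Step 1: The domain.} For $r$ near $1$ and $i=1,2$, consider the circular arcs
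\[
\gamma_i(r):=\{(c_i(r)+r\cos\varphi,\,r\sin\varphi):|\varphi|\le\vartheta_i(r)\},\qquad
\vartheta_1:=\frac\pi4,\quad\vartheta_2:=\frac{\pi(2-r)}{4r},\quad c_i'=\frac{r\vartheta_i'}{\sin\vartheta_i}.
\]
The equation for $c_i$ says that the endpoints move orthogonally to the arc. The normal velocity is $V_i=1+c_i'\cos\varphi$. At $r=1$,
\[
V_1=1,\qquad V_2=1-\frac\pi{\sqrt2}\cos\varphi\le1-\frac\pi2<0 .
\]
So each family foliates a channel with analytic walls, which the arcs meet orthogonally. The first channel is part of a convex sector.

Place the two channels apart. Join their ends on the concave sides of the arcs by a chamber, and close the other two ends by two more chambers, so as to obtain a smooth domain $\Omega$. Let $E^r$ be the region between $\gamma_1(r)$ and $\gamma_2(r)$. Its curvature is $1/r$ and its perimeter is $2r(\vartheta_1+\vartheta_2)=\pi$. Since $\int_{\gamma_i}V_i=r(2r\vartheta_i)'$, its area is also independent of $r$. We take $E_0:=E^1$, which determines $m$. A dilation achieves $|\Omega|=1$ and does not affect what follows.

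\textbf{Step 2: $E_0$ is a local minimizer.} Suppose that $F_j\to E_0$ in $L^1$, with $|F_j|=|E_0|$ and $\Per(F_j;\Omega)<\pi$. By lower semicontinuity, the perimeter of $F_j$ outside any neighborhood of $\Sigma_0$ tends to zero. By slicing, along a subsequence there are four fixed leaves, one on each side of each arc, on which the traces of $\chi_{F_j}$ equal $\chi_{E_0}$. They cut $\Omega$ into two shorter channels and three chambers.

In channel $i$, choose $r_i$ so that $E^{r_i}$ and $F_j$ have the same area there. We claim that the perimeter of $F_j$ in this channel is at least the length of $\gamma_i(r_i)$. For $i=1$ this is the isoperimetric inequality in a convex sector \cite{LP}. For $i=2$, the outer unit normal of the foliation is tangent to the walls and has divergence $1/r$. As $V_2<0$, the part of $E^{r_2}$ in the channel is a sublevel set of this divergence, and the claim follows from the divergence theorem.

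Let $t$ be the area of $F_j\triangle E_0$ in the chambers. The two lengths add up to at least $\pi-Ct$. By the relative isoperimetric inequality, the chambers contribute at least $ct^{1/2}$. Since $t\to0$, this contradicts $\Per(F_j;\Omega)<\pi$.

\textbf{Step 3: The flow.} Since $\mathcal BV_i=0$, at the endpoints of the arcs $A_{\partial\Omega}=\partial_\nu V_i/V_i\le0$. Thus $Q(\zeta,\zeta)\ge\int_{\Sigma_0}(\zeta')^2-\zeta^2$. Both arcs have length $\pi/2$, so $Q$ is positive definite on the functions with zero mean on each arc. These have codimension one among all functions with zero mean. Hence the kernel of $\nabla^2p(0)$ has dimension at most one.

As $\U$ contains the curve $r\mapsto E^r$, the set $E_0$ is of Morse--Bott type and $\U$ is that curve. On it $\F^{(2)}$ is a negative multiple of $r^{-2}$. By \eqref{flow}, $r$ is strictly decreasing in $s$.
\end{proof}

By Corollary \ref{critical}, the local minimizer just constructed is not the limit, in $L^1$ and in energy, of any sequence of critical points of $G_\e$. Isolated local minimizers always are \cite{KS}.

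\end{document}
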